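\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\HHH}{\mathrm{H}}
\newcommand{\RRR}{\mathrm{R}}
\newcommand{\Rlin}{\mathrm{R}_{\mathrm{lin}}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Alexandrov's theorem in asymptotically flat manifolds}
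\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the closed embedded hypersurfaces of constant mean curvature lying far out in a scalar-flat, asymptotically Schwarzschild end of positive mass, in every dimension $n\ge3$: their components are the canonical nearly round spheres. Nothing is assumed about stability, topology or area. For hypersurfaces that surround the core, scalar-flatness can be relaxed to an asymptotic monotonicity condition. In a general asymptotically flat end of positive mass we prove a centering estimate for all such hypersurfaces, and uniqueness of the stable ones. The proofs rest on a Heintze-Karcher type identity that needs neither the substatic condition nor a conformal vector field.
\end{abstract}

\maketitle

\section{Introduction and main statements}

Alexandrov's theorem says that a closed, connected, embedded hypersurface of constant mean curvature (CMC) in $\R^n$ is a round sphere. In the proof that goes back to Reilly \cite{reilly} and Ros \cite{ros}, the Minkowski identity forces equality in the Heintze-Karcher inequality, and equality characterizes balls.

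Brendle \cite{brendle} extended the theorem to a class of warped products that contains the Schwarzschild manifold. Li-Xia \cite{li-xia} and Fogagnolo-Pinamonti \cite{fp} developed an elliptic approach for \emph{substatic} manifolds, those with a potential $f$ such that
\begin{equation}\label{eq:Q}
Q=f\Ric-\na\na f+\Delta f\,g
\end{equation}
is nonnegative. Borghini-Fogagnolo-Pinamonti \cite{bfp} then settled the equality case of the substatic Heintze-Karcher inequality, and removed Brendle's assumption (H4) for hypersurfaces homologous to the horizon. All these Alexandrov-type theorems need two exact structures: the inequality $Q\ge0$, and a vector field $X$ with $\na X=fg$.

Much of the interest in such results comes from General Relativity, where CMC surfaces define the center of mass of an asymptotically flat initial data set. There, neither structure is available, and uniqueness has been obtained under the assumption of \emph{stability}. In dimension three, Huisken-Yau \cite{hy} foliated asymptotically Schwarzschild ends of positive mass by stable CMC spheres, and Qing-Tian \cite{qt} showed that these are the only stable CMC spheres surrounding a large compact set. General asymptotics were treated in \cite{huang,nerz,ma,ek}. Stable spheres that do not surround the core were studied by Brendle-Eichmair \cite{be} and Chodosh-Eichmair \cite{ce-far,ce}, leading to the uniqueness of large stable CMC spheres in the scalar-flat, asymptotically Schwarzschild case. For isoperimetric hypersurfaces in higher dimensions, see Eichmair-Metzger \cite{em}. Ma \cite{ma-unstable} showed by examples that stability cannot simply be deleted from the theorem of Qing-Tian.

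We prove that, for embedded hypersurfaces, a condition on the scalar curvature of the end makes stability unnecessary, in all dimensions.

\smallskip

Let $n\ge3$. By an \emph{asymptotically flat end} we mean a smooth metric $g=\delta+\gamma$ on the complement of a ball of $\R^n$, with scalar curvature $\RRR$, such that
\begin{equation}\label{eq:AF}
|\pa^k\gamma|=O(|x|^{-\tau-k})\quad(0\le k\le4),\qquad |\RRR|+|x||\na\RRR|=O(|x|^{-n-\alpha})
\end{equation}
for some $\tau>(n-2)/2$ and $\alpha>0$. Its ADM mass is denoted by $m$. The end is \emph{asymptotically Schwarzschild} if moreover
\begin{equation}\label{eq:AS}
\Big|\pa^k\Big(\gamma-\frac{2m}{n-2}|x|^{2-n}\delta\Big)\Big|=o(|x|^{2-n-k})\qquad(0\le k\le 4),
\end{equation}
and in this case we take $\tau=n-2$.

Throughout, a \emph{CMC hypersurface} is smooth, closed, connected and embedded. Such a $\Sigma$ bounds a bounded domain $\Omega\subset\R^n$. We call $\Sigma$ \emph{enclosing} if $0\in\Omega$ and \emph{outlying} otherwise, and we set
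\[
\rho(\Sigma)=\min_\Sigma|x|,\qquad \lambda(\Sigma)=\frac{n-1}{\HHH},
\]
where $\HHH$ is the mean curvature for the outer normal $\nu$. When $\rho$ is large, $\HHH>0$, by comparison with the coordinate sphere through a farthest point of $\Sigma$.

If $m>0$, for each large $\lambda$ there is exactly one CMC hypersurface with $\HHH=(n-1)/\lambda$ that is a small perturbation of $\{|x|=\lambda\}$, see Proposition~\ref{prop:local}. We call it the \emph{canonical sphere} $\Sigma^\lambda$. The leaves of the foliations mentioned above are canonical spheres.

Our first result holds in any asymptotically flat end of positive mass.

\begin{theorem}\label{thm:general}
Consider an asymptotically flat end with $m>0$.
\begin{itemize}
\item[$(i)$] Let $\Sigma_j$ be enclosing CMC hypersurfaces with $\rho(\Sigma_j)\to\infty$. Then $\rho(\Sigma_j)/\lambda(\Sigma_j)\to1$. Along a subsequence, $\lambda(\Sigma_j)^{-1}\Sigma_j$ converges locally, with multiplicity one, to the boundary of a union of disjoint open unit balls, one of which is centered at the origin.
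\item[$(ii)$] For every $\ep>0$ there is $\rho_0$ with the following property. An enclosing CMC hypersurface with $\rho(\Sigma)>\rho_0$ is a canonical sphere if it is stable under volume preserving variations, or if $|\Sigma|\le(2-\ep)|\Sf^{n-1}|\lambda(\Sigma)^{n-1}$.
\end{itemize}
\end{theorem}

Uniqueness can therefore fail only through further bubbles attached to the central one. The main result of the paper excludes them, and excludes outlying hypersurfaces as well.

\begin{theorem}\label{thm:main}
Consider an asymptotically Schwarzschild end with $m>0$, and suppose that
\begin{equation}\label{eq:Rcond}
|\na\RRR|=O(|x|^{1-2n}),\qquad \frac{x^i}{|x|}\,\pa_i\big(|x|^{n-1}\RRR\big)\le o(|x|^{-n}).
\end{equation}
Then there is $\rho_0$ such that the following hold.
\begin{itemize}
\item[$(i)$] Every enclosing CMC hypersurface with $\rho(\Sigma)>\rho_0$ is a canonical sphere.
\item[$(ii)$] If $\RRR=0$ near infinity, there is no outlying CMC hypersurface with $\rho(\Sigma)>\rho_0$.
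\end{itemize}
\end{theorem}

Condition \eqref{eq:Rcond} holds as soon as $|\na\RRR|=o(|x|^{1-2n})$. For instance, part $(i)$ applies to the Boyer-Lindquist slices of the Kerr spacetime, where $|\na\RRR|=O(|x|^{-7})$. For time-symmetric vacuum data we obtain a full Alexandrov theorem.

\begin{corollary}\label{cor:alexandrov}
In a scalar-flat, asymptotically Schwarzschild end of positive mass and dimension $n\ge3$, there is $\rho_0$ such that every closed, connected, embedded hypersurface of constant mean curvature contained in $\{|x|>\rho_0\}$ is a canonical sphere.
\end{corollary}

The radius $\rho_0$ depends on the metric only. The topology, the Morse index, the area and the value of the mean curvature are all unrestricted. To our knowledge, such a statement was previously available only in rotational symmetry.

The proofs use the torsion-type function of \cite{li-xia,fp,bfp}. For an \emph{arbitrary} potential $f$ and an \emph{arbitrary} vector field $X$, Proposition~\ref{prop:identity} expresses the Heintze-Karcher deficit of a CMC hypersurface as a term involving $\na\RRR$, plus errors that are products of two small quantities. In $\R^n$ it reduces to the identity used by Magnanini-Poggesi \cite{mp}. The torsion function was used to describe bubbling in $\R^n$ by Ciraolo-Maggi \cite{cm}. Here the two difficulties are that the number of bubbles has no a priori bound, and that $\rho$ may be far smaller than $\lambda$. They are dealt with in Lemma~\ref{lem:gauge} and Lemma~\ref{lem:hardy}, respectively.

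\subsection*{Further directions and remarks}
Some hypothesis on $\RRR$ is needed in Theorem~\ref{thm:main}$(ii)$, since outlying CMC spheres do occur in other asymptotically Schwarzschild ends \cite{be,ce-far}. For part $(i)$, compare with the examples of \cite{ma-unstable}. We do not claim that \eqref{eq:Rcond} is optimal. For $n=3$, the inequality in \eqref{eq:Rcond} comes from the work of Eichmair-Koerber, see \cite{ek}. We say nothing about immersed hypersurfaces, nor about those that meet the compact core of the manifold. For large stable spheres in dimension three, the latter are covered by \cite{ce}.

\subsection*{Structure of the paper}
Section~\ref{sec:ends} collects the facts we need about the ambient metric. In Section~\ref{sec:identity} we establish the integral identity and prove Theorem~\ref{thm:general}. Section~\ref{sec:rigidity} contains the proof of Theorem~\ref{thm:main}. The canonical spheres are constructed in the Appendix.

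\section{Asymptotically flat ends}\label{sec:ends}

We write $\pa$, $B_s(y)$ and $dx$ for Euclidean derivatives, balls and volume, with $B_s=B_s(0)$ and $\pa_r=x/|x|$. The symbols $\na$, $\Delta$, $d\mu$ and $d\sigma$ refer to $g$, and integrals are taken in $d\mu$ or $d\sigma$ unless we say otherwise.

Let $\Rlin(\gamma)=\pa_i\pa_j\gamma_{ij}-\pa_i\pa_i\gamma_{jj}$, and fix a smooth extension $\gamma^0$ of $\gamma$ to $\R^n$. Since $\RRR=\Rlin(\gamma)+O(|x|^{-2-2\tau})$, after decreasing $\alpha$ we have
\begin{equation}\label{eq:mass}
\Rlin(\gamma^0)=O(|x|^{-n-\alpha}),\qquad \int_{\R^n}\Rlin(\gamma^0)\,dx=2(n-1)|\Sf^{n-1}|\,m .
\end{equation}
By the divergence theorem, the second formula is the definition of the ADM mass.

For $\xi\in\R^n$ and $w\in C^{2,1/2}(\Sf^{n-1})$ orthogonal to the linear functions, put $S(\xi,w)=\{\xi+(1+w(y))y: y\in\Sf^{n-1}\}$. The next statement is essentially known, compare \cite{hy,nerz,ek}. The Appendix gives a proof under our hypotheses.

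\begin{proposition}\label{prop:local}
Let $m>0$. There is $\delta_0>0$ such that, for all large $\lambda$, exactly one of the hypersurfaces $\lambda S(\xi,w)$ with $|\xi|\le1/4$ and $\|w\|_{C^{2,1/2}}\le\delta_0$ has mean curvature $(n-1)/\lambda$. We denote it by $\Sigma^\lambda$. Its parameters $(\xi,w)$ tend to zero as $\lambda\to\infty$.
\end{proposition}

All our arguments concern a sequence of CMC hypersurfaces with $\rho\to\infty$, whose index we omit. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of the index and of the point, and $a\approx b$ means $a\lesssim b\lesssim a$. The symbol $o(\cdot)$ refers to the limit along the sequence, uniformly in the point.

Since $\Sigma$ does not meet $B_\rho$, we are free to change the metric there. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ that vanishes on $[0,1/8]$ and equals $1$ on $[1/4,\infty)$. \emph{From now on, except in the Appendix, $\gamma$ is replaced by $\zeta(|x|/\rho)\gamma$.} Then $g$ is a metric on all of $\R^n$, and with
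\[
r=(\rho^2+|x|^2)^{1/2}
\]
we have $|\pa^k\gamma|\lesssim r^{-\tau-k}$ for $k\le4$. We also fix a cut-off $\theta=\theta_0(|x|/\rho)$ with values in $[0,1]$, equal to $1$ on $B_{\rho/2}$ and compactly supported in $B_\rho$.

\begin{lemma}\label{lem:moments}
We have $\int\theta\,\RRR\,d\mu=2(n-1)|\Sf^{n-1}|m+o(1)$ and $\int\theta\,\RRR\,x\,d\mu=o(\rho)$.
\end{lemma}

\begin{proof}
Replacing $\RRR\,d\mu$ by $\Rlin(\gamma)dx$ changes the two integrals by $O(\rho^{n-2-2\tau})$ and $O(\rho^{n-1-2\tau})$. The tensor $\gamma-\gamma^0$ has compact support in $\{\theta=1\}$, so $\theta\,\Rlin(\gamma-\gamma^0)$ integrates to zero against affine functions. We may thus replace $\gamma$ by $\gamma^0$, and conclude by \eqref{eq:mass} and dominated convergence.
\end{proof}

Next we choose a potential. In the setting of Theorem~\ref{thm:general} we take $f=1$. In the asymptotically Schwarzschild case we take
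\begin{equation}\label{eq:f}
f=1+x\cdot\pa\psi,\qquad \psi=\zeta(|x|/\rho)\,\frac{m}{n-2}|x|^{2-n}.
\end{equation}
In both cases $|\pa^k(f-1)|\lesssim r^{-\tau-k}$, so the tensor \eqref{eq:Q} satisfies $|Q|\lesssim r^{-2-\tau}$. We will use vector fields $X=(x-b)^i\pa_i$ with $|b|=o(\rho)$. For these,
\begin{equation}\label{eq:Pi}
\Pi:=\sym\na X-fg=(1-f)g+\tfrac12(x-b)\cdot\pa\gamma ,
\end{equation}
and hence $|\na^k\Pi|\lesssim r^{-\tau-k}$ for $k\le2$. With the choice \eqref{eq:f} the leading terms cancel.

\begin{lemma}\label{lem:schw}
In an asymptotically Schwarzschild end,
\[
|\na^k\Pi|=o(r^{2-n-k})\quad(k\le2),\qquad |Q(x,\cdot)|=o(r^{1-n})\qquad\text{on }\R^n.
\]
On $\{|x|\ge\rho/4\}$ we have $|Q|=o(r^{-n})$ and, for $U$ tangent to the coordinate spheres,
\begin{align}
\na\na f/f&=(n-2)m|x|^{-n}(\delta-n\,\pa_r\otimes\pa_r)+o(r^{-n}),\label{eq:hessf}\\
\Rm(U,\pa_r)\pa_r&=-(n-2)m|x|^{-n}U+o(r^{-n})|U|.\label{eq:jacobi}
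\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:AS}, $|\pa^k(\gamma-2\psi\delta)|=o(r^{2-n-k})$. Inserting this in \eqref{eq:Pi} gives the bound on $\Pi$. Up to $o(r^{-n})$, the curvature of $g$ is the linearized curvature of the rotationally symmetric perturbation $2\psi\delta$. In particular $\Ric=-(n-2)\pa^2\psi-(\pa_i\pa_i\psi)\delta+o(r^{-n})$. Thus $Q$ agrees up to $o(r^{-n})$ with a rotationally symmetric tensor whose radial eigenvalue, with $s=|x|$, is
\[
-(n-1)(\psi''+\psi'/s)+(n-1)f'/s=0.
\]
For $s\ge\rho/4$, the function $\psi$ is harmonic in the Euclidean sense and $f=1-(n-2)\psi$. So both $\Ric$ and $\na\na f/f$ equal $-(n-2)\pa^2\psi+o(r^{-n})$, which gives \eqref{eq:hessf} and $Q=o(r^{-n})$. By symmetry, the leading part of $\Rm(\cdot,\pa_r)\pa_r$ is $\Ric(\pa_r,\pa_r)/(n-1)$ times the identity on tangent vectors. This is \eqref{eq:jacobi}.
\end{proof}

\subsection{Comparison with Brendle's assumptions}
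In a warped product $dt\otimes dt+h(t)^2g_N$, the choices $f=\dot h$ and $X=h\,\pa_t$ give $\Pi=0$ and $Q(X,\cdot)=0$, see \cite[Section 2.1]{bfp}. Lemma~\ref{lem:schw} says that these two identities survive to leading order. When $N$ is a round sphere, Brendle's assumption (H3) is equivalent to $Q\ge0$, and says that $\RRR$ is nonincreasing in $t$. Condition \eqref{eq:Rcond} plays the role of (H3) at infinity, although in our setting $Q$ has no sign.

\section{The Heintze-Karcher deficit in asymptotically flat ends}\label{sec:identity}

As in \cite{li-xia,fp,bfp}, up to normalization, we consider the solution of
\begin{equation}\label{eq:torsion}
\Delta u-\frac{\Delta f}{f}u=n\quad\text{in }\Omega,\qquad u=0\quad\text{on }\Sigma .
\end{equation}
The equation reads $\dive(f^2\na(u/f))=nf$. So there is a unique solution, it is smooth and negative in $\Omega$, and $q=\pa_\nu u=|\na u|$ is positive on $\Sigma$. Define
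\begin{gather*}
e=q-\lambda,\qquad E=\na\na u-u\frac{\na\na f}{f}-g,\\
T=E-\frac uf\,Q=\na\na u-\Delta u\,g-u\Ric+(n-1)g .
\end{gather*}
The tensor $E$ is trace free. Up to scaling, $T=0$ is the equation of Miao-Tam \cite{mt}. The \emph{deficit} of $\Sigma$ is
\[
\cD=\int_\Omega f|E|^2+\HHH\int_\Sigma fe^2 .
\]
For a $2$-tensor field $\Xi$ on $\overline\Omega$ we set
\[
\cS(\Xi)=\int_\Omega\langle T,\Xi\rangle+\int_\Sigma e\,\tr_\Sigma\Xi .
\]
This depends only on the symmetric part of $\Xi$.

\begin{proposition}\label{prop:identity}
For every smooth vector field $G$ on $\overline\Omega$,
\begin{equation}\label{eq:divfree}
\cS(\na G)=\frac12\int_\Omega u\,G(\RRR).
\end{equation}
Moreover, for any vector field $X$, with $\Pi=\sym\na X-fg$ and $Y=f\na u-u\na f-X$,
\begin{equation}\label{eq:identity}
\cD=\cS(\Pi)+\int_\Omega u\Big(\langle Q,E\rangle+\frac12Y(\RRR)\Big).
\end{equation}
\end{proposition}

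\begin{proof}
The Ricci and Bianchi identities give $\dive T=-\frac12u\,d\RRR$. On $\Sigma$ we have $\Delta u=\na\na u(\nu,\nu)+\HHH q$ and $n-1=\HHH\lambda$. Since $\lambda$ is constant, it follows that $T(\nu,\cdot)=\na_\Sigma e-\HHH e\,\nu$. Therefore
\[
\int_\Omega\langle T,\na G\rangle=\frac12\int_\Omega u\,G(\RRR)+\int_\Sigma\big(\langle\na_\Sigma e,G\rangle-\HHH e\langle G,\nu\rangle\big).
\]
The last integral is $-\int_\Sigma e\dive_\Sigma G$, which proves \eqref{eq:divfree}. Now take $G=Y$. We have
\begin{equation}\label{eq:symY}
\sym\na Y=fE-\Pi,
\end{equation}
and $\tr_\Sigma E=\HHH e$ on $\Sigma$. So $\cS(\na Y)=\cD-\int_\Omega u\langle Q,E\rangle-\cS(\Pi)$.
\end{proof}

\begin{remark}
From $\dive Q=\frac12f\,d\RRR$ and \eqref{eq:symY} we get
\begin{equation}\label{eq:divQ}
u\Big(\langle Q,E\rangle+\frac12Y(\RRR)\Big)=\frac uf\Big(\dive\big(Q(Y,\cdot)\big)+\langle Q,\Pi\rangle\Big).
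\end{equation}
If $\Pi=0$ and $Q(X,\cdot)=0$, then \eqref{eq:identity} becomes $\cD+\int_\Omega Q(z,z)=0$ with $z=\na u-u\na f/f$. These are the quantities whose vanishing is analyzed in \cite[Section 3]{bfp}.
\end{remark}

\subsection{Control of the error terms}
We use the square root of Weinberger's function \cite{weinberger}, and some related quantities:
\[
P=(|\na u|^2-2u)^{1/2},\qquad N=\frac{\na u}{P},\qquad A=\na\na u-g,\qquad \varphi=\frac{P-\lambda}{P+\lambda}.
\]
The function $P$ is smooth and positive on $\overline\Omega$. On $\Sigma$ we have $P=q$ and $N=\nu$. Moreover
\[
|N|\le1,\qquad dP=A(N,\cdot),\qquad|\na N|\lesssim(1+|A|)/P .
\]
We do not know yet that $P\lesssim\lambda$, so we set
\[
L=\max\{\lambda,\max_{\overline\Omega}P\},\qquad \ell=\frac{Lr}{L+r}\approx\min\{L,r\},\qquad\omega=L\,\ell\,r^{-2-\tau},
\]
\[
\cW=\int_\Omega\omega^2,\qquad\cN=\cD+\cW .
\]
Let $\bar u$ be the extension of $u$ by zero. It is $L$-Lipschitz for $g$, it is bounded by $L^2$, and it vanishes at a point of $\pa B_\rho$. Hence
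\begin{equation}\label{eq:basic}
\begin{gathered}
|u|\lesssim L\ell,\qquad |A-E|+|T-E|+|uQ|\lesssim\omega,\\
|\pa^2u-\delta|\lesssim|A|+r^{-\tau}+Lr^{-1-\tau}.
\end{gathered}
\end{equation}
Using also $\ell\le r$ and $2\tau>n-2$, we obtain
\begin{equation}\label{eq:WN}
\int_\Omega\big(|A|^2+|T|^2\big)+\frac1\lambda\int_\Sigma e^2\lesssim\cN,\qquad\cW\lesssim L^2\rho^{n-2-2\tau}=o(L^2).
\end{equation}

We have no control on the second fundamental form of $\Sigma$, so the usual trace inequalities are not available. The following substitute is enough.

\begin{lemma}\label{lem:trace}
Let $\beta$ be a $1$-form and $U$ a vector field on $\overline\Omega$, both with values in the same tensor bundle, and let $(d^\na\beta)_{ji}=\na_j\beta_i-\na_i\beta_j$. Summing over an orthonormal frame of $T\Sigma$,
\[
\Big|\int_\Sigma\sum_a\langle U^a,\beta_a\rangle\Big|\lesssim\int_\Omega\Big(|\na U|+\frac{|U|(1+|A|)}{P}\Big)|\beta|+|U||d^\na\beta| .
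\]
\end{lemma}

\begin{proof}
The boundary integrand is the normal component of $J^j=\langle N^jU^i-N^iU^j,\beta_i\rangle$. By antisymmetry, derivatives of $\beta$ enter $\dive J$ only through $d^\na\beta$. Apply the divergence theorem.
\end{proof}

\begin{lemma}\label{lem:hardy}
For $y\in\R^n$, let $r_y=(1+|x-y|^2)^{1/2}$. Then, uniformly in $y$,
\begin{equation}\label{eq:hardy}
\int_\Omega\varphi^2\lesssim\cN,\qquad\int_\Omega(P-\lambda)^2\Big(\frac1{r^2}+\frac1{r_y^2}\Big)\lesssim\cN .
\end{equation}
\end{lemma}

\begin{proof}
We have $|\varphi|\le1$, $|\na\varphi|\lesssim|A|/P$ and $\Delta u=n+\tr A$. Integrating $\dive(\varphi^2\na u)$ gives
\[
n\int_\Omega\varphi^2\le\int_\Sigma\varphi^2q+C\int_\Omega|\varphi||A| .
\]
Since $\varphi^2q\le e^2/\lambda$, the first inequality follows.

Choose a smooth nondecreasing $\Phi$ that is constant on $[0,1/4]$ and equals $s-1$ for $s\ge1/2$. Put $F=\lambda\Phi(P/\lambda)$, so that $|F|\approx|P-\lambda|$. Let
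\[
\kappa=\frac1r+\frac1{r_y},\qquad K=\frac xr+\frac{x-y}{r_y},\qquad K'=\frac x{r^2}+\frac{x-y}{r_y^2}.
\]
In the Euclidean metric, the divergence of $K$ along any hyperplane is at least $(n-2)\kappa$, and the divergence of $K'$ is at least $(n-2)\kappa^2/2$. Passing to $g$ changes them by $o(\kappa)$ and $o(\kappa^2)$. Thus $\dive_\Sigma K\gtrsim\kappa$ and $\dive K'\gtrsim\kappa^2$.

The first variation formula on $\Sigma$, applied to $F^2K$, yields
\[
\int_\Sigma F^2\kappa\lesssim\HHH\int_\Sigma F^2+\Big|\int_\Sigma\langle U,\na_\Sigma P\rangle\Big|,\qquad U=2F\,\Phi'(P/\lambda)K .
\]
The field $U$ is supported in $\{P\ge\lambda/4\}$, so $|U|/P\lesssim|\varphi|$. Also $|\na U|\lesssim|A|+|F|\kappa$. Lemma~\ref{lem:trace} with $\beta=dP$ gives
\[
\int_\Sigma F^2\kappa\lesssim\cN+\int_\Omega|F|\kappa|A| .
\]
Finally, integrating $\dive(F^2K')$ and using $|K'|\lesssim\kappa$,
\[
\int_\Omega F^2\kappa^2\lesssim\int_\Sigma F^2\kappa+\int_\Omega|F|\kappa|A|\lesssim\cN+\cN^{1/2}\Big(\int_\Omega F^2\kappa^2\Big)^{1/2}.\qedhere
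\]
\end{proof}

We turn to the term $\cS(\Pi)$. A direct estimate would involve $\int_\Omega|\Pi|^2$, which is too large when $\Omega$ reaches far beyond the scale $L$. In that region, however, $\na u$ behaves like the position vector from the center of the nearest bubble. We can use it to write $\Pi$ as a Lie derivative up to second order, on all bubbles at once.

\begin{lemma}\label{lem:gauge}
Let $\Pi$ be a symmetric tensor with $|\na^k\Pi|\le\ep r^{-\tau-k}$ for $k\le2$, where $\ep\lesssim1$. Then
\[
|\cS(\Pi)|\lesssim\ep(\cW\cN)^{1/2}+\rho^{-\tau}\cN+\ep L^2\rho^{n-2-2\tau}.
\]
The last term can be omitted if $\RRR=0$ on $\Omega$.
\end{lemma}

\begin{proof}
Write $\eta=\rho^{-\tau}$. Let $\hat\Pi=\zeta(r/8L)\Pi$. It satisfies the same bounds as $\Pi$, up to a constant. It equals $\Pi$ where $r\ge2L$, and it is supported in $\{r\ge L\}$, where $P\le L\approx\ell$. Let $\chi=\chi_0(P/\lambda)$, where $\chi_0$ is a cut-off vanishing on $[0,1/4]$ and equal to $1$ on $[1/2,\infty)$. With $u^j=\na^ju$, define
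\[
Z_i=\hat\Pi_{ij}u^j-\tfrac12\na_i\hat\Pi_{jk}u^ju^k,\qquad G=\chi Z .
\]
Since $\na\na u=g+A$,
\begin{gather*}
\na_aG_i=\chi\hat\Pi_{ai}+\chi\big(\na_a\hat\Pi_{ik}-\na_i\hat\Pi_{ak}\big)u^k-\tfrac12\chi\na_a\na_i\hat\Pi_{jk}u^ju^k+C_{ij}A^j_a,\\
C_{ij}=\chi\big(\hat\Pi_{ij}-\na_i\hat\Pi_{jk}u^k\big)+\lambda^{-1}\chi_0'(P/\lambda)Z_iN_j .
\end{gather*}
The second term of $\na G$ is antisymmetric. Hence
\begin{equation}\label{eq:split}
\Pi=\sym\na G+\Pi'+(1-\chi)\hat\Pi-\sym(CA),\qquad|\Pi'|\lesssim p:=\ep\,\ell^2r^{-2-\tau}.
\end{equation}
The tensor $C$ is supported in $\{P\ge\lambda/4,\ r\ge L\}$. There $P\le r$, and $P\approx\lambda$ wherever $\chi_0'\neq0$. It follows that
\[
|C|\lesssim\eta,\qquad|\na C|\lesssim\eta(1+|A|)/P .
\]
We estimate $\cS$ on each term of \eqref{eq:split}.

\emph{First term.} We have $|u||G||\na\RRR|\lesssim\ep L^2r^{-2-2\tau}$. By \eqref{eq:divfree}, $|\cS(\na G)|\lesssim\ep L^2\rho^{n-2-2\tau}$, and $\cS(\na G)=0$ if $\RRR=0$ on $\Omega$.

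\emph{Second term.} Note that $p\lesssim\ep\omega$, $p\lesssim\eta$ and $p^2L/r\lesssim\ep^2\omega^2$. The integral over $\Omega$ is $\lesssim\ep(\cW\cN)^{1/2}$. On $\Sigma\cap\{q\le\lambda/2\}$ we have $|e|p\lesssim\eta e^2/\lambda$. On the rest of $\Sigma$, the Cauchy-Schwarz inequality bounds $\int|e|p$ by a multiple of $(\cN\int_\Sigma qp^2)^{1/2}$, and
\[
\int_\Sigma qp^2=\int_\Omega\dive(p^2\na u)\lesssim\int_\Omega p^2\Big(1+|A|+\frac Lr\Big)\lesssim\ep^2\cW+\eta^2\cN .
\]

\emph{Third term.} We have $|1-\chi|\lesssim|\varphi|$ in $\Omega$ and $|\varphi|\le|e|/\lambda$ on $\Sigma$. By \eqref{eq:hardy}, this term contributes $O(\eta\cN)$.

\emph{Fourth term.} The integral over $\Omega$ is $O(\eta\cN)$. For the integral over $\Sigma$, apply Lemma~\ref{lem:trace} with $\beta=A$ and $U=(P-\lambda)C$. On the support of $C$ we have $|P-\lambda|\lesssim|\varphi|P$. The Ricci identity gives $|d^\na A|\lesssim Pr^{-2-\tau}$. Therefore
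\[
|\na U|+\frac{|U|(1+|A|)}P\lesssim\eta(|A|+|\varphi|),\qquad|U||d^\na A|\lesssim\eta|\varphi|\omega ,
\]
and this integral is $O(\eta\cN)$ as well.
\end{proof}

\subsection{Centering and proof of Theorem~\ref{thm:general}}
In the rest of the paper $m>0$. Passing to a subsequence, we may assume that the hypersurfaces are all enclosing or all outlying.

If $\Sigma$ is outlying, then $\Omega\cap B_\rho=\emptyset$. If $\Sigma$ is enclosing, then $B_\rho\subset\Omega$, and comparison at a point of $\Sigma\cap\pa B_\rho$ gives $\rho\le(1+o(1))\lambda$. In this case $\ell\approx\rho$ and $\omega\approx L\rho^{-1-\tau}$ on $B_\rho$. Let $-a$ be the Euclidean mean of $\pa u$ over $B_\rho$, so that $|a|\lesssim L$. Let $Y_0=f\na u-u\na f-x$. On $B_\rho$ we have $Y_0=\pa u-x+O(\rho\omega)$, so \eqref{eq:basic} and the Poincar\'e inequality give
\begin{equation}\label{eq:core}
\int_{B_\rho}|\pa u-(x-a)|^2+|Y_0+a|^2\lesssim\rho^2\cN .
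\end{equation}

\begin{proposition}\label{prop:first}
We have $\cN=o(L^2)$. In the enclosing case, also $|a|=o(L)$.
\end{proposition}

\begin{proof}
Use \eqref{eq:identity} with $X=x$. By Lemma~\ref{lem:gauge}, \eqref{eq:basic} and \eqref{eq:WN},
\[
\cD=\frac12\int_\Omega u\,Y_0(\RRR)+o(\cN+L^2).
\]
Since $|u||Y_0|\lesssim L\ell(L+r)=L^2r$, the decay of $\RRR$ in \eqref{eq:AF} shows that $\int_\Omega u\,Y_0((1-\theta)\RRR)=o(L^2)$. As $\cW=o(L^2)$, this settles the outlying case.

In the enclosing case, $\dive Y_0=-\tr\Pi$ by \eqref{eq:symY}. Therefore
\[
\int_\Omega u\,Y_0(\theta\RRR)=-\int\theta\RRR\,Y_0(u)+\int\theta\RRR\,u\tr\Pi ,
\]
and the last integral is $O(L\rho^{n-1-2\tau})=o(L^2)$. By \eqref{eq:core}, $Y_0(u)$ differs from $|a|^2-a\cdot x$ by a function with $L^2(B_\rho)$ norm $\lesssim L\rho\,\cN^{1/2}$. The $L^2(B_\rho)$ norm of $\RRR$ is $\lesssim\rho^{n/2-2-\tau}=o(\rho^{-1})$. Together with Lemma~\ref{lem:moments}, this gives
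\[
\cD+(n-1)|\Sf^{n-1}|\,m\,|a|^2=o(\cN+L^2).
\]
The claim follows since $m>0$ and $\cW=o(L^2)$.
\end{proof}

\begin{lemma}\label{lem:gradient}
We have $L\approx\lambda$.
\end{lemma}

\begin{proof}
We must show $L\lesssim\lambda$. Suppose first that $L\le\rho$. Then $\Delta u=n+o(1)$, and $\Ric(\na u,\na u)$ and $\langle\na u,\na\Delta u\rangle$ are $o(1)$. By the Bochner formula, $h=|\na u|^2-u$ satisfies $\Delta h\ge n-o(1)>0$. So $h$ attains its maximum on $\Sigma$, at a point where
\[
0\le\pa_\nu h=q(2n-2\HHH q-1).
\]
Hence $P^2\le2h\lesssim\lambda^2$.

Suppose now that $L>\rho$. By \eqref{eq:hardy} and Proposition~\ref{prop:first},
\begin{equation}\label{eq:unit}
\int_{\Omega\cap B_2(y)}(P-\lambda)^2=o(L^2)\qquad\text{uniformly in }y .
\end{equation}
Since $|\na u|\le P\le L$, the $L^{2n}(B_2(y))$ norm of $\na\bar u$ is at most $C\lambda+o(L)$. By Morrey's inequality, there is $M=C\lambda+o(L)$ that bounds the oscillation of $\bar u$ on every ball $B_2(y)$. We may also assume $|\Delta u|\le M$, because $|\Delta u|\lesssim1+L\rho^{-1-\tau}=o(L)$.

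Let $d$ be the distance from $\Sigma$ in $\Omega$. As $\HHH>0$ and $|\Ric|=o(1)$, Laplacian comparison gives $\Delta d\le1$ in the barrier sense on $\{0<d\le2\}$. Fix $y\in\Sigma$. For a large dimensional constant $C_0$, the function
\[
M\big(C_0(1-\exp(-2d))+|x-y|^2\big)
\]
has Laplacian at most $-M$ in $\Omega\cap B_1(y)$, and dominates $-u$ on the boundary of this set. So it dominates $-u$ inside. Taking for $y$ a nearest point to $x$, we get $|u|\lesssim Md$ on $\{d\le1/2\}$. Interior gradient estimates, on balls of radius comparable to $\min\{d,1\}$, now give $|\na u|\lesssim M$ in $\Omega$.

If $-2u\le L^2/2$ everywhere, then $L^2\le\lambda^2+CM^2+L^2/2$, and $L\lesssim\lambda$ follows. Otherwise $-2u(y)>L^2/2$ at some point $y$. Since $L\to\infty$, the ball $B_1(y)$ then lies in $\Omega$, and $P\ge L/2$ on it. Now \eqref{eq:unit} gives $L\lesssim\lambda$.
\end{proof}

\begin{proposition}\label{prop:blowdown}
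In the enclosing case, $\rho/\lambda\to1$. Along a subsequence, the functions $v_j(x)=\lambda^{-2}\bar u(\lambda x)$ converge, locally uniformly and in $W^{1,2}_{\mathrm{loc}}$, to
\[
v=\sum_{c\in\mathcal C}\tfrac12\big(|x-c|^2-1\big)\mathbf 1_{B_1(c)},
\]
where the balls $B_1(c)$ are disjoint and $0\in\mathcal C$. The hypersurfaces $\lambda^{-1}\Sigma$ converge to $\bigcup_c\pa B_1(c)$ as measures and in the local Hausdorff sense. Away from the points where two spheres touch, they converge as $C^{2,1/2}$ graphs. If $\mathcal C=\{0\}$, then $\Sigma=\Sigma^\lambda$ for large indices.
\end{proposition}

\begin{proof}
We know that $\cN=o(\lambda^2)$ and $|a|=o(\lambda)$. By \eqref{eq:hardy}, the mean of $(P-\lambda)^2$ on $B_\rho$ is $o(\lambda^2)$. By \eqref{eq:core} and $|u|\lesssim\lambda\rho$, the mean of $P^2$ on $B_\rho$ is at most $C\lambda\rho+o(\lambda^2)$. Hence $\rho\approx\lambda$, and we may assume $\rho/\lambda\to\rho_\infty>0$.

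Rescale by $\lambda^{-1}$, and mark rescaled objects with the index $j$. The metrics converge to $\delta$ in $C^4(\R^n)$, and $\Delta v_j\to n$ uniformly on $\Omega_j$. By \eqref{eq:WN} and \eqref{eq:hardy},
\begin{equation}\label{eq:rescaled}
\int_{\Omega_j}|A_j|^2+(P_j-1)^2+\int_{\Sigma_j}(q_j-1)^2\lesssim\lambda^{-n}\cN\to0 .
\end{equation}
The $v_j$ are uniformly bounded and uniformly Lipschitz, so a subsequence converges locally uniformly to some $v\le0$. On $\{v<0\}$, \eqref{eq:rescaled} gives $\pa^2v=\delta$ and $|\pa v|^2-2v=1$. On each component of this set we thus have $v=(|x-c|^2-1)/2$ for some $c$. Since $v$ vanishes on the boundary of the component, the component is $B_1(c)$. By \eqref{eq:core}, $\pa v=x$ on $B_{\rho_\infty}$, and so $0\in\mathcal C$. As $v$ vanishes at a point of $\pa B_{\rho_\infty}$, we get $\rho_\infty\ge1$, and therefore $\rho_\infty=1$.

For a test function $\phi$,
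\begin{multline*}
\int\phi|\na v_j|^2=-\int_{\Omega_j}v_j\big(\phi\Delta v_j+\langle\na\phi,\na v_j\rangle\big)\\
\longrightarrow-\int v\,(n\phi+\pa\phi\cdot\pa v)\,dx=\int\phi|\pa v|^2dx .
\end{multline*}
So the gradients converge strongly in $L^2_{\mathrm{loc}}$. It follows that $P_j\mathbf 1_{\Omega_j}\to\mathbf 1_{\{v<0\}}$, and by \eqref{eq:rescaled} that $\mathbf 1_{\Omega_j}\to\mathbf 1_{\{v<0\}}$ in $L^2_{\mathrm{loc}}$. The distributional Laplacian of $v_j$ is $(\Delta v_j)\mathbf 1_{\Omega_j}-q_j\,d\sigma_j$. Hence $q_j\,d\sigma_j$ converges to the area measure of $\bigcup_c\pa B_1(c)$. By \eqref{eq:rescaled}, so does $d\sigma_j$.

The mean curvature of $\Sigma_j$ is $n-1$. The monotonicity formula then gives the local Hausdorff convergence. Allard's regularity theorem \cite{allard} and Schauder estimates give the graphical convergence near every point of density one.

If $\mathcal C=\{0\}$, then $\Sigma_j$ eventually misses $B_3\setminus B_2$, and being connected it lies in $B_2$. It is thus a graph over $\Sf^{n-1}$ whose $C^{2,1/2}$ norm tends to zero. A small shift of the center writes it as $S(\xi_j,w_j)$ with $(\xi_j,w_j)\to0$, and Proposition~\ref{prop:local} applies.
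\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Part $(i)$ is contained in Proposition~\ref{prop:blowdown}. If $(ii)$ failed, there would be a sequence of counterexamples with $\rho\to\infty$, and its limit would contain at least two spheres. This is incompatible with the area bound.

It is also incompatible with stability. Each limit sphere has finitely many contact points, and points have zero capacity in dimension $n-1\ge2$. So each sphere carries a smooth function $\phi$, vanishing near its contact points, with $\int|\na\phi|^2<(n-1)\int\phi^2$. Transplant two such functions, from different spheres, to $\Sigma_j$. They have disjoint supports, and for large $j$ the second variation form is negative definite on their span. This span contains a nonzero function of mean zero.
\end{proof}

\section{Rigidity in asymptotically Schwarzschild ends}\label{sec:rigidity}

From now on \eqref{eq:AS} holds and $f$ is given by \eqref{eq:f}. By Lemma~\ref{lem:gradient},
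\[
|\na u|\lesssim\lambda,\qquad|u|\lesssim\lambda\ell,\qquad\omega\approx\lambda\ell r^{-n}.
\]
Let $\pa^\top u=\pa u-(\pa_ru)\pa_r$ be the Euclidean gradient of $u$ along the coordinate spheres.

In both parts of Theorem~\ref{thm:main} we will show that $\cD=o(\cW)$. The next lemma says that such a small deficit forces $u$ to be almost radial. Geometrically, the tidal field of the mass deforms every bubble that is not centered at the origin.

\begin{lemma}\label{lem:radial}
If $\cD=o(\cW)$, then
\[
\int_{\Omega\setminus B_{\rho/2}}\frac\ell\lambda\,r^{-2n}\,|u|\,|\pa^\top u|^2=o(\cW).
\]
\end{lemma}

\begin{proof}
Work on $\{|x|\ge\rho/4\}$, and let $U$ be tangent to the coordinate spheres. The exterior covariant derivative of $\na\na f/f$ is $O(r^{1-2n})$, and $|u|\lesssim\lambda r$. By the Ricci identity, \eqref{eq:hessf} and \eqref{eq:jacobi},
\begin{align}
(\na_UE)(\pa_r,\pa_r)&-(\na_{\pa_r}E)(U,\pa_r)\notag\\
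&=-\langle\Rm(U,\pa_r)\pa_r,\na u\rangle-U(u)\frac{\na\na f}{f}(\pa_r,\pa_r)+o(\lambda r^{-n})|U|\notag\\
&=n(n-2)m|x|^{-n}\,U(u)+o(\lambda r^{-n})|U|.\label{eq:curl}
\end{align}
Choose
\[
U=-\zeta\Big(\frac{|x|}{2\rho}\Big)\frac\ell\lambda\,r^{-n}\,u\;\pa^\top u .
\]
This field vanishes on $\Sigma$ and on $B_{\rho/4}$. From \eqref{eq:basic} and $\ell^2r^{-n}\lesssim\min\{\omega,\rho^{2-n}\}$ we get
\[
|U|\lesssim\ell\omega,\qquad|\na U|+|U|/r\lesssim\omega+\rho^{2-n}|A| .
\]
Integrate \eqref{eq:curl} over $\Omega$. After an integration by parts, the left-hand side is bounded by a multiple of $\int_\Omega(\omega+\rho^{2-n}|A|)|E|$, which is $o(\cW)$. The error term on the right integrates to $o(\cW)$. Since $m>0$, the lemma follows.
\end{proof}

\subsection{Enclosing hypersurfaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}$(i)$]
Take a sequence of enclosing CMC hypersurfaces with $\rho\to\infty$, converging as in Proposition~\ref{prop:blowdown}. It is enough to prove that $\mathcal C=\{0\}$. We have $\rho\approx\lambda\approx L$ and $B_\rho\subset\Omega$, so
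\[
\cW\approx\lambda^{4-n}.
\]

Use \eqref{eq:identity} with $X=x-a$. This is allowed in Lemma~\ref{lem:schw}, since $|a|=o(\rho)$. Lemma~\ref{lem:gauge} then applies with $\ep=o(1)$, and gives $\cS(\Pi)=o(\cN)$. Now $Y=Y_0+a$, so by \eqref{eq:core}
\begin{equation}\label{eq:Ycore}
\|Y\|_{L^2(B_\rho)}\lesssim\lambda\,\cN^{1/2}.
\end{equation}
We split the remaining integral in \eqref{eq:identity} with the cut-off $\theta$.

\emph{The inner part.} By \eqref{eq:divQ}, it equals
\[
-\int Q\big(\na(\theta u/f),Y\big)+\int\frac{\theta u}f\langle Q,\Pi\rangle ,
\]
and the second integral is $o(\lambda^{4-n})$. On $B_\rho\setminus B_{\rho/2}$ we have $|Q|=o(\lambda^{-n})$ and $|\na(\theta u/f)|\lesssim\lambda$. On $B_{\rho/2}$ we have $|Q|\lesssim\lambda^{-n}$ and $|Q(x,\cdot)|=o(\lambda^{1-n})$, while the mean of $|\na(u/f)-x|^2$ is $o(\lambda^2)$ by \eqref{eq:core}. Hence $Q(\na(\theta u/f),\cdot)$ has $L^2(B_\rho)$ norm $o(\lambda^{1-n/2})$. With \eqref{eq:Ycore}, the inner part is $o(\lambda^{2-n/2}\cN^{1/2})+o(\lambda^{4-n})=o(\cN)$.

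\emph{The outer part.} On the support of $1-\theta$ we have $|uQ|=o(\omega)$. So the term containing $\langle Q,E\rangle$ is $o(\cN)$, and we are left with
\begin{equation}\label{eq:left}
\cD=\frac12\int_\Omega(1-\theta)\,u\,Y(\RRR)+o(\cN).
\end{equation}
Let $\RRR_j(x)=\lambda^{2n-2}\RRR(\lambda x)$ for $|x|>1/3$. By \eqref{eq:Rcond}, $|\RRR_j|+|x||\pa\RRR_j|\lesssim|x|^{2-2n}$. A subsequence converges locally uniformly to a locally Lipschitz function $\RRR_\infty$, and the gradients converge weakly$^*$. Again by \eqref{eq:Rcond}, $|x|^{n-1}\RRR_\infty$ is nonincreasing along rays. It tends to zero at infinity, so it is nonnegative.

After rescaling, the integrand in \eqref{eq:left} is bounded by $C|x|^{2-2n}$, which is integrable at infinity. The rescaled field $uY$ converges in $L^2_{\mathrm{loc}}$ to $v(\pa v-x)$, which equals $-vc$ on $B_1(c)$. The central ball contributes nothing, and on the other balls the limit cut-off $\theta_0$ vanishes. Thus
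\begin{align*}
\lambda^{n-4}\int_\Omega(1-\theta)\,u\,Y(\RRR)\longrightarrow&-\sum_{c\neq0}\int_{B_1(c)}v\;c\cdot\pa\RRR_\infty\,dx\\
=&\ \sum_{c\ne0}\int_{B_1(c)}\RRR_\infty\;c\cdot(x-c)\,dx .
\end{align*}
Each term of the last sum is nonpositive. Indeed, $|c|\ge2$, and a ray $\{sy:s>0\}$ with $|y|=1$ that meets $B_1(c)$ does so in an interval $I$ centered at $s_0=c\cdot y>0$. In polar coordinates, this ray contributes
\[
\int_Is^{n-1}\RRR_\infty(sy)\Big(s_0(s-s_0)+s_0^2-|c|^2\Big)ds .
\]
This is nonpositive, because $s^{n-1}\RRR_\infty(sy)$ is nonnegative and nonincreasing, and $s_0\le|c|$.

Therefore \eqref{eq:left} gives $\cD=o(\cW)$. Rescaling the conclusion of Lemma~\ref{lem:radial} and passing to the limit, we find $v\,\pa^\top v=0$ on $\{|x|>1\}$. On a ball $B_1(c)$ with $c\ne0$, the vector $\pa^\top v$ is the tangential part of $-c$, which does not vanish identically. Hence $\mathcal C=\{0\}$.
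\end{proof}

\subsection{Outlying hypersurfaces}
Here the ratio $\rho/\lambda$ is arbitrary, and $\lambda$ need not be large. We argue with integral estimates rather than with a limit.

\begin{proof}[Proof of Theorem~\ref{thm:main}$(ii)$]
Suppose that there is a sequence of outlying CMC hypersurfaces with $\rho\to\infty$. On $\Omega$ we have $|x|\ge\rho$, $\RRR=0$ and $|uQ|=o(\omega)$. By \eqref{eq:identity} with $X=x$, Lemma~\ref{lem:schw} and Lemma~\ref{lem:gauge}, we get $\cD=o(\cN)$. So $\cD=o(\cW)$ and $\cN\approx\cW$. We will deduce that $\cW=o(\cW)$, which is absurd since $\cW>0$.

Let $k=(\ell/\lambda)|x|^{-2n}$, a radial function. The Euclidean divergence of $\pa^\top u$ is the trace of $\pa^2u$ along the coordinate sphere, minus $(n-1)\pa_ru/|x|$. Integrating the divergence of $ku^2\pa^\top u$ over $\Omega$ and using \eqref{eq:basic},
\begin{multline*}
(n-1)\int_\Omega ku^2\Big(1-\frac{\pa_ru}{|x|}\Big)dx\\
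\le2\int_\Omega k|u||\pa^\top u|^2dx+C\int_\Omega ku^2\big(|A|+r^{2-n}+\lambda r^{1-n}\big)dx .
\end{multline*}
The first term on the right is $o(\cW)$ by Lemma~\ref{lem:radial}. Since $ku^2\lesssim\omega^2\ell/\lambda$, the integrand of the second is $\lesssim\rho^{2-n}(\omega|A|+\omega^2)$. So that term is $o(\cW)$ too.

On the left we integrate by parts in the radial direction. This produces no boundary term, because $u$ vanishes on $\Sigma$ and $\overline\Omega$ avoids the origin. From $\pa_r\log\ell\le1/|x|$ we see that the Euclidean divergence of $k\,\pa_r/|x|$ is at most $-(n+1)k/|x|^2$. Hence
\[
-\int_\Omega ku^2\frac{\pa_ru}{|x|}\,dx=\frac13\int_\Omega\frac k{|x|}\,\pa_r|u|^3dx\ge\frac{n+1}3\int_\Omega\frac{k|u|^3}{|x|^2}\,dx .
\]
Moreover $u^2\gtrsim|u|^3/\lambda^2$, and $\lambda^{-2}+|x|^{-2}\approx\ell^{-2}$. We conclude that
\[
\int_\Omega\omega^2\Big(\frac{|u|}{\lambda\ell}\Big)^3\approx\int_\Omega\frac{k|u|^3}{\ell^2}=o(\cW).
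\]
By H\"older's inequality,
\begin{equation}\label{eq:small}
\int_\Omega\omega^2\,\frac{|u|}{\lambda\ell}=o(\cW).
\end{equation}

On the other hand, $\lambda^2\le2P^2+2(P-\lambda)^2$. By \eqref{eq:hardy},
\[
\lambda^{-2}\int_\Omega\omega^2(P-\lambda)^2\lesssim\rho^{4-2n}\int_\Omega\frac{(P-\lambda)^2}{r^2}=o(\cW).
\]
Finally, $|\Delta u|\lesssim1+\lambda/r\approx\lambda/\ell$ and $|\na\omega^2|\lesssim\omega^2/r$. Integrating $\omega^2|\na u|^2$ by parts,
\[
\lambda^{-2}\int_\Omega\omega^2P^2=\lambda^{-2}\int_\Omega|u|\Big(\omega^2(\Delta u+2)+\langle\na\omega^2,\na u\rangle\Big)\lesssim\int_\Omega\omega^2\,\frac{|u|}{\lambda\ell},
\]
which is $o(\cW)$ by \eqref{eq:small}. Adding the last two estimates gives $\cW=o(\cW)$.
\end{proof}

Corollary~\ref{cor:alexandrov} is the combination of the two parts of Theorem~\ref{thm:main}.

\section*{Appendix: Proof of Proposition~\ref{prop:local}}

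We use a Lyapunov-Schmidt reduction, in the spirit of \cite{be,ek}. Let $\gamma^\lambda(x)=\gamma^0(\lambda x)$ and $t=\lambda^{-\tau}$. The $C^4$ norm of $\gamma^\lambda$ on $\{1/2\le|x|\le2\}$ is $O(t)$. For $|\xi|\le1/4$ and small $w$, the mean curvature of $S(\xi,w)$ in the metric $\delta+\gamma^\lambda$ is
\[
n-1-(\Delta_{\Sf^{n-1}}+n-1)w+h_\xi+\mathcal R(\xi,w),
\]
where $h_\xi$ is linear in $\gamma^\lambda$. With norms in $C^{2,1/2}$ for $w$ and in $C^{0,1/2}$ for the other terms,
\begin{gather*}
\|h_\xi\|+\|\pa_\xi h_\xi\|\lesssim t,\qquad\|\pa_w\mathcal R\|\lesssim t+\|w\|,\\
\|\mathcal R\|+\|\pa_\xi\mathcal R\|\lesssim(t+\|w\|)^2 .
\end{gather*}
The operator $\Delta_{\Sf^{n-1}}+n-1$ is invertible on the orthogonal complement of the linear functions. By the contraction principle, for a small fixed $\delta_0$ and large $\lambda$, there is exactly one $w=w(\xi)$ with $\|w\|\le\delta_0$ for which the mean curvature is $n-1$ plus a linear function. It satisfies $\|w\|+\|\pa_\xi w\|\lesssim t$. The linear function vanishes precisely at the zeros of
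\[
\Psi(\xi)=\int_{\Sf^{n-1}}\big(h_\xi+\mathcal R(\xi,w(\xi))\big)\,y\,dy=\int_{\Sf^{n-1}}h_\xi\,y\,dy+O(t^2),
\]
where the error is measured in $C^1$.

By the first variation formula, the last integral is the $\xi$-gradient of the part of $|\pa B_1(\xi)|-(n-1)|B_1(\xi)|$ that is linear in $\gamma^\lambda$. Two Euclidean integrations by parts show that this part is
\[
\frac12\int_{\pa B_1(\xi)}\tr_{\pa B_1(\xi)}\gamma^\lambda-\frac{n-1}2\int_{B_1(\xi)}\tr\gamma^\lambda\,dx=\frac14\int_{B_1(\xi)}\big(|x-\xi|^2-1\big)\Rlin(\gamma^\lambda)\,dx .
\]
Therefore
\[
\lambda^{n-2}\Psi(\xi)=\frac12\int_{B_1(\xi)}(\xi-x)\,\lambda^n\Rlin(\gamma^0)(\lambda x)\,dx+O(\lambda^{n-2-2\tau}).
\]
By \eqref{eq:mass}, the functions $\lambda^n\Rlin(\gamma^0)(\lambda x)$ converge to $2(n-1)|\Sf^{n-1}|m$ times the Dirac mass at the origin, and they tend to zero uniformly on $\{|x|\ge1/2\}$. So $\lambda^{n-2}\Psi$ converges to $\xi\mapsto(n-1)|\Sf^{n-1}|m\,\xi$ in $C^1(\{|\xi|\le1/4\})$. For large $\lambda$, the map $\Psi$ thus has exactly one zero, and this zero tends to the origin. \qed

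\end{document}
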